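\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\numberwithin{equation}{section}

\newcommand{\enum}{\textup{(\roman*)}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\typeF}{\mathsf{F}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\id}{id}

\title{Boundedly acyclic groups of type $\typeF$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finite aspherical $2$-complex whose fundamental group is non-amenable and boundedly acyclic. More generally, every finitely generated group embeds into a boundedly acyclic group whose classifying space is obtained from the original one by attaching finitely many cells of dimension at most two. As applications, we show that every group of type~$\typeF$ embeds into a boundedly acyclic group of type~$\typeF$, and that such groups can have non-zero Euler characteristic.
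\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Johnson and Trauber, the real bounded cohomology of an amenable group vanishes in all positive degrees~\cite{Johnson,Gromov82}. Groups with this vanishing property are called \emph{boundedly acyclic}. They can take the place of amenable groups in several basic results, such as the mapping theorem~\cite{MR,LMR} and the theory of covers~\cite{CCM}. For geometric applications, one would like them to be of \emph{type~$\typeF$}, that is, to be fundamental groups of finite aspherical complexes.

Many non-amenable boundedly acyclic groups are known. The first examples were groups of compactly supported homeomorphisms~\cite{MM}. They were followed by mitotic and binate groups~\cite{Loeh,FLMbinate}, lamplighter groups~\cite{Monod22}, and further classes of groups with many commuting subgroups~\cite{CFLM,FMN}. There are finitely presented examples~\cite{FLM} and examples of type~$\typeF_\infty$~\cite{Monod22}, and every group of type~$\typeF_n$ embeds into a boundedly acyclic group of type~$\typeF_n$~\cite{WWZZ}. However, to our knowledge, all the known non-amenable examples have infinite cohomological dimension. For non-amenable groups of finite dimension, vanishing has been proved only in a finite range of degrees, for instance for certain $S$-arithmetic groups below twice the rank~\cite{Flatmates}.

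This leaves the question whether a non-amenable boundedly acyclic group can be of type~$\typeF$, or even just of finite cohomological dimension. It is the natural end point of the search for examples with good finiteness properties in~\cite{FLM}, and it arises in the study of the relation between simplicial volume and the Euler characteristic~\cite{LoMR}. We answer it affirmatively with the following embedding theorem.

\begin{thm}[Theorem~\ref{thm:main}]
\label{thm:intro main}
Let $X$ be a connected aspherical CW-complex with finitely generated fundamental group. Then $X$ is a subcomplex of a connected CW-complex~$Z$ with the following properties:
\begin{enumerate}[label=\enum]
\item $Z$ is obtained from~$X$ by attaching finitely many cells of dimension~$\le 2$;
\item $Z$ is aspherical and $\pi_1(X)\to\pi_1(Z)$ is injective;
\item $\pi_1(Z)$ is boundedly acyclic.
\end{enumerate}
\end{thm}

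In particular, every group of type~$\typeF$ embeds into a boundedly acyclic group of type~$\typeF$ (Corollary~\ref{cor:finiteness}). Taking for~$X$ a wedge of two circles, we obtain:

\begin{thm}[Corollary~\ref{cor:two-complex}]
\label{thm:intro two}
There is a finite aspherical $2$-complex whose fundamental group is boundedly acyclic and contains a non-abelian free group. Every sufficiently large integer is the Euler characteristic of such a complex.
\end{thm}

Dimension two is optimal, since non-trivial groups of cohomological dimension one are free. Theorem~\ref{thm:intro two} also separates bounded acyclicity from amenability in a second way. Infinite amenable groups have vanishing $\ell^2$-Betti numbers~\cite{CG}, whereas these groups have positive second $\ell^2$-Betti number.

\medskip
Our starting point is the approach of Li, Moraschini and Raptis to the Serre spectral sequence in bounded cohomology~\cite{LMR}. They work with arbitrary simplicial sets, compute over one simplex of the base at a time, and assemble the results by means of uniform bounds on primitives. We apply this scheme to the short simplices in the nerve of a free group, and to maps with finite fibers that are \emph{not} Kan fibrations. Only the bottom row of the spectral sequence is needed, and there it amounts to averaging (Remark~\ref{rem:bottom row}).

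A map of this kind can have two families of sections that are indistinguishable over each simplex of the base, although no two sections share a long path. We make one family homotopic to the identity of the free group and the other one null-homotopic. The first property of the sections then kills bounded cohomology. The second one is a small cancellation condition, and it survives when the free group is replaced by any of its quotients.

The remaining tools are classical. The small cancellation argument is of the graphical kind introduced by Gromov~\cite{Gromov03,Ollivier}, and we combine it with Gersten's results on diagrammatic reducibility~\cite{Gersten}. To reach a finite complex, we use Sapir's aspherical Higman embedding theorem~\cite{Sapir} together with a variant of Higman's rope trick~\cite{Higman}. The last step is an ascending HNN extension. Such extensions were used to produce boundedly acyclic groups in~\cite{FLM}, following Monod and Popa~\cite{MP}, and to produce finite presentations in~\cite{Grigorchuk}.

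\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:bc} contains the two facts about bounded cohomology that we need. Section~\ref{sec:ua} introduces universally aspherical maps. In Section~\ref{sec:infinite} we construct an infinite $2$-complex that kills the bounded cohomology of a free group, and in Section~\ref{sec:finite} we replace it by a finite one. Theorem~\ref{thm:intro main} is proved in Section~\ref{sec:main}, and Section~\ref{sec:applications} collects the applications.

\section{Bounded cohomology of simplicial sets and fiberwise means}
\label{sec:bc}

\subsection{Preliminaries}
All bounded cohomology groups have trivial real coefficients. For a simplicial set~$L$, we write $H^*_b(L)$ for the cohomology of the complex $C^n_b(L)\coloneqq\ell^\infty(L_n)$. For a group~$\Gamma$ with nerve~$N\Gamma$, we have $H^*_b(\Gamma)=H^*_b(N\Gamma)$.

Two maps $L\to M$ are \emph{joined by a homotopy} if they are the two ends of a single map $L\times\Delta^1\to M$. For example, this holds for the nerves of naturally isomorphic functors. The prism operator gives the following estimate.

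\begin{lemma}[{\cite[Lemma~3.4]{LMR}}]
\label{lem:prism}
Let $u,v\colon L\to M$ be joined by a homotopy and let $\alpha\in C^n_b(M)$ be a cocycle, $n\ge1$. Then $u^*\alpha-v^*\alpha=\delta\beta$ for a cochain~$\beta$ with $\|\beta\|_\infty\le n\cdot\|\alpha\|_\infty$.
\end{lemma}

\subsection{Balanced families of maps}

\begin{defi}[Balanced families]
Let $A$ be a non-empty finite set. Two families $(f_a)_{a\in A}$ and $(g_a)_{a\in A}$ of simplicial maps $L\to M$ are \emph{balanced} if for every simplex~$\tau$ of~$L$ there is a permutation~$\pi_\tau$ of~$A$ such that $f_a(\tau)=g_{\pi_\tau(a)}(\tau)$ for all $a\in A$.
\end{defi}

\begin{rem}
\label{rem:bottom row}
Let $P\subset L\times M$ be the union of the graphs of the maps $f_a$ and~$g_a$, and let $p\colon P\to L$ be the projection. Then $C^n_b(P)$ is the bounded product of the spaces $\ell^\infty(p^{-1}(\tau))$ for $\tau\in L_n$. These spaces form a coefficient system on the simplex category of~$L$. It plays the role of the bottom row in the Serre spectral sequence of a map that need not be a Kan fibration~\cite[Remark~4.5]{LMR}.

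Each of the two families of sections pushes the uniform measure on~$A$ to a mean on every fiber, and so defines a morphism from this system to the constant system~$\R$. The families are balanced exactly when the two morphisms agree. If $p$ is a covering and $L$ is connected, this forces the families to agree up to a single permutation. It is therefore essential that we do not restrict to fibrations.
\end{rem}

\begin{prop}[Fiberwise criterion]
\label{prop:criterion}
Let $u,v\colon L\to M$ be simplicial maps, and let $L$ be the union of simplicial subsets $L_1\subset L_2\subset\cdots$. Suppose that for every~$r$ there are a finite covering $q\colon\widehat L_r\to L_r$ of constant positive degree and balanced families of maps $f_a,g_a\colon\widehat L_r\to M$ such that
\begin{enumerate}[label=\enum]
\item each~$f_a$ is joined to $u\circ q$ by a homotopy;
\item each~$g_a$ is joined to $v\circ q$ by a homotopy.
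\end{enumerate}
Then $u^*=v^*\colon H^n_b(M)\to H^n_b(L)$ for all $n\ge1$.
\end{prop}

\begin{proof}
Let $\alpha\in C^n_b(M)$ be a cocycle and fix~$r$. Since the families are balanced, we have $\sum_af_a^*\alpha=\sum_ag_a^*\alpha$. Hence
\[
q^*(u^*\alpha-v^*\alpha)=\frac1{|A|}\sum_{a\in A}\bigl((q^*u^*\alpha-f_a^*\alpha)+(g_a^*\alpha-q^*v^*\alpha)\bigr).
\]
By Lemma~\ref{lem:prism}, this cochain has a primitive of norm at most $2n\|\alpha\|_\infty$. Averaging over the fibers of~$q$ is a cochain map of norm at most~$1$ and is left inverse to~$q^*$. We obtain $\beta_r\in C^{n-1}_b(L_r)$ with
\[
\delta\beta_r=(u^*\alpha-v^*\alpha)|_{L_r}\qquad\text{and}\qquad\|\beta_r\|_\infty\le2n\|\alpha\|_\infty.
\]
The bound does not depend on~$r$. So the pointwise limit of the~$\beta_r$ along a non-principal ultrafilter is a bounded primitive of $u^*\alpha-v^*\alpha$ on~$L$.
\end{proof}

\subsection{Testing classes on free groups}
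The next lemma allows us to detect bounded classes on a free group. In degree two it is due to Bouarich~\cite{Bouarich}. The proof is the idempotent argument of Ellis~\cite{Ellis}, carried out in a semigroup of means. We include it to keep the paper self-contained and claim no priority for it.

\begin{lemma}
\label{lem:epi}
If $\pi\colon F\to H$ is a surjective group homomorphism, then the map $\pi^*\colon H^n_b(H)\to H^n_b(F)$ is injective for every~$n$.
\end{lemma}

\begin{proof}
For means $\mu,\nu$ on $\ell^\infty(F)$, define a mean~$\mu\nu$ by
\[
(\mu\nu)(f)\coloneqq\int\Bigl(\int f(xy)\,d\nu(y)\Bigr)d\mu(x).
\]
This product is associative, and for fixed~$\nu$ the map $\mu\mapsto\mu\nu$ is affine and weak-$*$ continuous. For $h\in H$, let $M_h$ be the set of means that give mass~$1$ to $\pi^{-1}(h)$. It is non-empty, convex and weak-$*$ compact, and $M_gM_h\subset M_{gh}$.

By Zorn's lemma, there is a minimal non-empty closed convex subset $J\subset M_1$ with $M_1J\subset J$. Let $\nu\in J$. The set $\{\mu\in J\mid\mu\nu=\mu\}$ is non-empty by the Markov--Kakutani theorem. It is also closed, convex and stable under left multiplication by~$M_1$, so it equals~$J$. Thus $\mu\nu=\mu$ for all $\mu,\nu\in J$. Fix $e\in J$. Then $ee=e$, and $e\lambda e=e$ for every $\lambda\in M_1$ because $\lambda e\in J$.

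For $\lambda,\lambda'\in M_h$ and $\kappa\in M_{h^{-1}}$, it follows that
\[
e\lambda e=e\lambda\,\bigl(e(\kappa e\lambda')e\bigr)=\bigl(e(\lambda e\kappa)e\bigr)\,\lambda'e=e\lambda'e.
\]
So $\mu_h\coloneqq e\lambda e\in M_h$ does not depend on $\lambda\in M_h$, and hence $\mu_g\mu_h=\mu_{gh}$. Define $S\colon C^n_b(NF)\to C^n_b(NH)$ by the iterated integral
\[
(Sf)(h_1,\dots,h_n)\coloneqq\int\cdots\int f(x_1,\dots,x_n)\,d\mu_{h_n}(x_n)\cdots d\mu_{h_1}(x_1).
\]
This map commutes with the inner coface operators because $\mu_g\mu_h=\mu_{gh}$, and with the outer ones because means have total mass~$1$. Finally, $S\circ\pi^*=\id$ since $\mu_h\in M_h$.
\end{proof}

\section{Universally aspherical maps}
\label{sec:ua}

\subsection{Definition and formal properties}
All spaces are connected CW-complexes, and maps are taken to be pointed and cellular. For maps $B\leftarrow U\to V$, we write $B\cup_UV$ for the homotopy pushout. We denote by $R(S)$ the \emph{rose} on a set~$S$, that is, the wedge of circles indexed by~$S$.

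We will repeatedly use the theorem on graphs of spaces~\cite{SW}. If all vertex and edge spaces are aspherical and all attaching maps are $\pi_1$-injective, then the total space is aspherical and the vertex spaces are $\pi_1$-injective in it.

\begin{defi}[Universally aspherical map]
A map $U\to V$ is \emph{universally aspherical} if for every aspherical space~$B$ and every map $U\to B$, the space $B\cup_UV$ is aspherical and $\pi_1(B)\to\pi_1(B\cup_UV)$ is injective.
\end{defi}

The map $U\to B$ is not required to be $\pi_1$-injective. The definition is a topological relative of the congruence extension property and of the Cohen--Lyndon property~\cite{CL}.

\begin{lemma}
\label{lem:formal}
The following hold:
\begin{enumerate}[label=\enum]
\item homotopy equivalences are universally aspherical;
\item compositions of universally aspherical maps are universally aspherical;
\item if $V$ is aspherical, then $U\to U\vee V$ is universally aspherical.
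\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) is clear. Part~(ii) follows from $B\cup_UW\simeq(B\cup_UV)\cup_VW$, and part~(iii) from $B\cup_U(U\vee V)\simeq B\vee V$.
\end{proof}

\subsection{Diagrammatic reducibility}
A \emph{spherical diagram} over a combinatorial $2$-complex~$V$ is a combinatorial map to~$V$ from a cell decomposition of~$S^2$. It is \emph{reduced} if it is locally injective away from the vertices, that is, if no two faces are folded onto each other across a common edge. The complex~$V$ is \emph{diagrammatically reducible} if it has no reduced spherical diagram.

\begin{thm}[Sieradski, Gersten \cite{Sieradski,Gersten}; see also~\cite{BP}]
\label{thm:gersten}
The following hold:
\begin{enumerate}[label=\enum]
\item every diagrammatically reducible $2$-complex is aspherical;
\item let $\langle T\mid(\bar\rho_k)_k\rangle$ be a presentation with diagrammatically reducible presentation complex. Let $G$ be a group, and let $\rho_k\in G*F(T)$ be obtained by inserting arbitrary elements of~$G$ between the letters of~$\bar\rho_k$. Then the map $G\to(G*F(T))/\langle\!\langle(\rho_k)_k\rangle\!\rangle$ is injective.
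\end{enumerate}
\end{thm}

\begin{lemma}
\label{lem:DR}
Let $K$ be the complex of a presentation with generating set $S\sqcup T$. Suppose that deleting the letters of~$S$ from the relators leaves non-empty cyclically reduced words, and that the complex~$\bar K$ of the resulting presentation on~$T$ is diagrammatically reducible. Then $R(S)\to K$ is universally aspherical.
\end{lemma}

\begin{proof}
Let $R(S)\to B$ be a map to an aspherical space. Up to homotopy, the pushout~$B'$ is obtained from~$B$ by attaching the remaining cells of~$K$. By Theorem~\ref{thm:gersten}~(ii), the map $\pi_1(B)\to\pi_1(B')$ is injective. Hence the preimage of~$B$ in the universal cover of~$B'$ is a disjoint union of contractible subcomplexes. Collapsing each of them to a point is a homotopy equivalence onto a simply connected $2$-complex~$V$.

The natural combinatorial map $V\to\bar K$ is a covering away from the vertices. It therefore takes reduced spherical diagrams to reduced spherical diagrams, so $V$ is diagrammatically reducible. By Theorem~\ref{thm:gersten}~(i), the complex~$V$ is contractible. Thus $B'$ is aspherical.
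\end{proof}

\section{Killing the bounded cohomology of a free group}
\label{sec:infinite}

Let $F$ be the free group on $s_1,s_2,\dots$, and let $R_\infty$ be the corresponding rose. In this section we prove:

\begin{thm}
\label{thm:infinite}
There is a presentation with countably many generators, including $s_1,s_2,\dots$, and with a computable infinite list of relators of length at most~$4$, whose complex~$K$ has the following properties:
\begin{enumerate}[label=\enum]
\item the inclusion $R_\infty\to K$ is universally aspherical;
\item the induced homomorphism $\iota\colon F\to\pi_1(K)$ is zero on~$H^n_b$ for all $n\ge1$.
\end{enumerate}
\end{thm}

\subsection{Colorings of a graph of large girth}
Fix an integer $r\ge1$ and put $F_r\coloneqq\langle s_1,\dots,s_r\rangle$. By residual finiteness, $F_r$ has a finite quotient~$Q$ whose Cayley graph~$\calG$ has girth at least $6(2r+1)$. Such a quotient can be found by an exhaustive search. The edges of~$\calG$ are the pairs $e=(v,s)$ with $v\in Q$ and $s\in\{s_1,\dots,s_r\}$, where $e$ runs from~$v$ to~$vs$. Let $E$ be the set of edges, and let $d(e,e')$ be the distance between the midpoints of $e$ and~$e'$. Put $A\coloneqq(\Z/2)^E$.

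\begin{defi}[Sheets and colors]
A \emph{sheet} is a pair $\sigma=(a,\varepsilon)$ with $a\in A$ and $\varepsilon\in\{0,1\}$. The \emph{color} of an edge~$e$ in the sheet~$\sigma$ is
\[
\sigma[e]\coloneqq\bigl(a_e+\varepsilon,\ (a_u)_{u\in E,\ d(u,e)>r}\bigr).
\]
\end{defi}

\begin{lemma}
\label{lem:sheets}
The following hold:
\begin{enumerate}[label=\enum]
\item if $I\subset E$ has diameter at most~$r$, then for every $a\in A$ the sheets $(a,1)$ and $(a+1_I,0)$ give the same color to each edge of~$I$;
\item if two distinct sheets give the same color to each edge of a non-backtracking path in~$\calG$, then the path has at most $2r+1$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $e\in I$, the first entry of both colors is $a_e+1$. The other entries agree because no edge~$u$ with $d(u,e)>r$ lies in~$I$.

(ii) Let the sheets be $(a,\varepsilon)$ and $(a',\varepsilon')$, and assume that the path is non-trivial. Then $a\ne a'$, since otherwise the first entries of the colors would differ on every edge. Choose $u\in E$ with $a_u\ne a'_u$. Every edge~$e$ on which the two sheets agree satisfies $d(u,e)\le r$. So the path lies in the ball of radius $r+\frac12$ around the midpoint of~$u$. By the girth assumption, this ball is a tree, and its diameter is at most $2r+1$.
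\end{proof}

\subsection{The presentation}
For each $r\ge1$ we adjoin the following generators to $s_1,s_2,\dots$:
\begin{itemize}
\item a letter $z_{e,c}$ for every edge~$e$ and every color~$c$ that $e$ receives in some sheet;
\item a letter $p_{\sigma,v}$ for every sheet~$\sigma$ and every vertex $v\in Q$.
\end{itemize}
For every sheet $\sigma=(a,\varepsilon)$ and every edge $e=(v,s)$, we impose the relation
\begin{equation}
\label{eqn:relation}
z_{e,\sigma[e]}=p_{\sigma,v}\cdot s^{\varepsilon}\cdot p_{\sigma,vs}^{-1}.
\end{equation}
The new letters for different values of~$r$ are distinct. Let $K$ be the complex of the resulting presentation. Its relators have length $3$ or~$4$, and they can be listed by an algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:infinite}~(i)]
Deleting the letters~$s_i$ leaves relators consisting of three distinct letters. By Lemma~\ref{lem:DR}, it suffices to show that the resulting complex~$\bar K$ has no reduced spherical diagram. Suppose that there is one. Any two of its faces are connected by a chain of faces sharing edges, so it involves a single value of~$r$. Each face is a triangle labeled by a pair $(\sigma,e)$. We call the corner between its two $p$-edges the \emph{apex}.

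The terminal end of a $p$-edge lies at the apex in every triangle containing it, and the label of a $p$-edge determines the sheet. Hence, if one corner at a vertex of the diagram is an apex, then all corners at this vertex are apexes and all triangles around it have the same sheet~$\sigma$. Reading the labels of these triangles in cyclic order gives a closed path in~$\calG$. This path does not backtrack, even cyclically, because two adjacent triangles with the same label would be folded onto each other. So it has at least $6(2r+1)$ edges.

Now erase the $p$-edges and the apex vertices. This leaves a cell decomposition of~$S^2$ whose edges are the $z$-edges. Each face has a sheet, and its boundary reads a cyclically non-backtracking path in~$\calG$ of length at least $6(2r+1)$. In particular, there are no vertices of valence one. The two sides of an edge have different sheets. Indeed, the letter $z_{e,c}$ determines~$e$, so equal sheets would again give a folded pair of triangles.

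Consider a path of edges whose interior vertices have valence two. It reads a non-backtracking path in~$\calG$ on which two distinct sheets give the same colors. By Lemma~\ref{lem:sheets}~(ii), it has at most $2r+1$ edges. Therefore the $1$-skeleton is not a circle, and after suppressing the vertices of valence two, every vertex has valence at least~$3$ and every face has at least $6$ sides. If $n_i$ denotes the number of $i$-cells, we get
\[
2=n_0-n_1+n_2\le\tfrac23n_1-n_1+\tfrac13n_1=0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}~(ii)]
We apply Proposition~\ref{prop:criterion} to $L=NF$ and $M=N\pi_1(K)$, with $u=N\iota$ and $v$ the constant map. Let $L_r\subset NF$ consist of the simplices $(g_1,\dots,g_n)$ with $g_i\in F_r$ and $|g_1|+\dots+|g_n|\le r$, where $|\cdot|$ is the word length. These are simplicial subsets, and they exhaust~$NF$.

Fix~$r$. Let $\calQ$ be the groupoid with object set~$Q$ and a morphism $(w,g)\colon w\to wg$ for all $w\in Q$ and $g\in F_r$. We compose morphisms from left to right. This groupoid is free on the graph~$\calG$, and $N\calQ\to NF_r$ is a covering of degree~$|Q|$. Let $q\colon\widehat L_r\to L_r$ be its restriction to~$L_r$.

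Each sheet $\sigma=(a,\varepsilon)$ defines a functor $\varphi_\sigma\colon\calQ\to\pi_1(K)$ by $e\mapsto z_{e,\sigma[e]}$. By~\eqref{eqn:relation}, we have
\[
\varphi_\sigma(w,g)=p_{\sigma,w}\cdot\iota(g)^\varepsilon\cdot p_{\sigma,wg}^{-1}.
\]
Thus $\varphi_\sigma$ is naturally isomorphic to the functor $(w,g)\mapsto\iota(g)$ if $\varepsilon=1$, and to the constant functor if $\varepsilon=0$. Let $f_a$ and $g_a$ be the restrictions to~$\widehat L_r$ of the nerves of $\varphi_{(a,1)}$ and $\varphi_{(a,0)}$, respectively. They satisfy conditions (i) and~(ii) of Proposition~\ref{prop:criterion}.

It remains to see that the two families are balanced. A simplex~$\tau$ of~$\widehat L_r$ traces a path of length at most~$r$ in~$\calG$, and its image under~$N\varphi_\sigma$ depends only on the colors of the edges of this path. The set~$I$ of these edges has diameter at most~$r$. By Lemma~\ref{lem:sheets}~(i), we have $f_a(\tau)=g_{a+1_I}(\tau)$ for all $a\in A$, as required.

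Since the constant map is zero on~$H^n_b$ for $n\ge1$, so is~$\iota$.
\end{proof}

\section{Passing to a finite complex}
\label{sec:finite}

We use the following theorem. A presentation is called \emph{aspherical} if its presentation complex is aspherical.

\begin{thm}[Sapir \cite{Sapir}]
\label{thm:sapir}
Every finitely generated group with an aspherical recursive presentation embeds into a group with a finite aspherical presentation.
\end{thm}

Applying it directly to~$\pi_1(K)$ would give no control over the pushouts $B\cup_KY$. We will instead apply it to two auxiliary HNN extensions of free groups, and deduce a relative version.

\begin{thm}[Relative Higman embedding]
\label{thm:higman}
Let $K$ be the complex of a presentation $\langle g_i\ (i\in\N)\mid\rho_k\ (k\in\Z)\rangle$ such that $k\mapsto\rho_k$ is computable and the relators have bounded length. Then there is a universally aspherical map $K\to Y$ to a finite $2$-complex~$Y$.
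\end{thm}

\begin{proof}
\emph{Step 1: Splitting the relators.}
Let $K_1$ be the wedge of~$K$ with the rose on new letters $b$, $c$ and $x_i$ ($i\in\N$). Put $y_i\coloneqq x_ig_i$. The fundamental group of the $1$-skeleton $K_1^{(1)}$ is free on $b$, $c$, the~$x_i$ and the~$y_i$. Consider its free factors
\[
\Phi_x\coloneqq\langle b,c,x_i\ (i\in\N)\rangle\qquad\text{and}\qquad\Phi_y\coloneqq\langle b,c,y_i\ (i\in\N)\rangle.
\]
Substitute $g_i=x_i^{-1}y_i$ in the relators. Since they have bounded length, there is an $m\ge2$ such that we can computably write
\[
\rho_k=w_{k,1}\cdots w_{k,m},
\]
where $w_{k,j}$ is a possibly empty word in the~$x_i$ for odd~$j$, and in the~$y_i$ for even~$j$.

For $0\le j<m$ put $t_{k,j}\coloneqq b^{mk+j}\,c\,b^{-mk-j}$. These elements form a free family. Put also $t_{k,m}\coloneqq t_{k,0}$ and
\[
\ell_{k,j}\coloneqq t_{k,j-1}\cdot w_{k,j}\cdot t_{k,j}^{-1}\qquad(1\le j\le m).
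\]
Then $\ell_{k,j}$ lies in~$\Phi_x$ for odd~$j$ and in~$\Phi_y$ for even~$j$, and
\begin{equation}
\label{eqn:product}
\ell_{k,1}\cdots\ell_{k,m}=t_{k,0}\,\rho_k\,t_{k,0}^{-1}.
\end{equation}
The retraction onto $\langle b,c\rangle$ sends $\ell_{k,j}$ to $t_{k,j-1}t_{k,j}^{-1}$. Hence:
\begin{equation}
\label{eqn:free}
\text{for every $j_0$, the images of the $\ell_{k,j}$ with $j\ne j_0$ form a free family in $\langle b,c\rangle$.}
\end{equation}
In particular, $(\ell_{k,j})_{k\in\Z}$ is a free family for each fixed~$j$.

\smallskip
\emph{Step 2: Reducing to finitely many generators.}
Let $D_x$ be the multiple HNN extension of~$\Phi_x$ with a stable letter~$\gamma_j$ for each odd~$j$ and the relations
\begin{equation}
\label{eqn:gamma}
\gamma_j\,\ell_{k,j}\,\gamma_j^{-1}=\ell_{k+1,j}\qquad(k\in\Z).
\end{equation}
Define $D_y$ in the same way from~$\Phi_y$ and the even~$j$.

Embed $\Phi_x$ into the free group on $b,c,\xi,\eta$ by $x_i\mapsto\xi^i\eta\xi^{-i}$. The relations~\eqref{eqn:gamma} define a multiple HNN extension of this larger free group, which contains~$D_x$. It is finitely generated, and its presentation is recursive. The presentation is also aspherical, because its complex is a graph of spaces built from roses with $\pi_1$-injective attaching maps. By Theorem~\ref{thm:sapir}, there is a finite aspherical $2$-complex~$P_x$ with $D_x\le\pi_1(P_x)$. Choose $P_y$ with $D_y\le\pi_1(P_y)$ in the same way.

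Consider the finite $2$-complex
\[
Y_0\coloneqq P_x\cup_{R(\{b,c\})}P_y.
\]
Up to homotopy, it is obtained from~$K_1^{(1)}$ by attaching $P_x$ and~$P_y$ along roses representing $\Phi_x$ and~$\Phi_y$. Let $Y_1$ be obtained from~$Y_0$ by attaching one $2$-cell for each relator~$\rho_k$. There is a natural map $K_1\to Y_1$.

\smallskip
\emph{Step 3: Reducing to finitely many relators.}
Let $C$ be the complex of the presentation
\[
\Bigl\langle\lambda_1,\dots,\lambda_m,\gamma_1,\dots,\gamma_m\Bigm|(\gamma_1^k\lambda_1\gamma_1^{-k})\cdots(\gamma_m^k\lambda_m\gamma_m^{-k})\quad(k\in\Z)\Bigr\rangle.
\]
Introduce the generators $\lambda_{k,j}\coloneqq\gamma_j^k\lambda_j\gamma_j^{-k}$ and the group
\[
\Lambda\coloneqq\langle\lambda_{k,j}\mid\lambda_{k,1}\cdots\lambda_{k,m}\ (k\in\Z)\rangle.
\]
This group is free on the $\lambda_{k,j}$ with $j\ne j_0$, for any~$j_0$. Up to homotopy, $C$ is the graph of spaces of the multiple HNN extension of~$\Lambda$ with relations $\gamma_j\lambda_{k,j}\gamma_j^{-1}=\lambda_{k+1,j}$. In particular, $C$ is aspherical.

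Map $C^{(1)}$ to~$Y_0$ by $\lambda_j\mapsto\ell_{0,j}$ and $\gamma_j\mapsto\gamma_j$. By \eqref{eqn:product} and~\eqref{eqn:gamma}, the $k$-th relator of~$C$ is sent to a conjugate of~$\rho_k$. After a homotopy of the attaching maps, we may therefore assume that $Y_1$ is the pushout of $Y_0$ and~$C$ along~$C^{(1)}$. Let $\kappa\colon C\to Y_1$ be the resulting map.

The automorphism $\lambda_j\mapsto\gamma_j\lambda_j\gamma_j^{-1}$, $\gamma_j\mapsto\gamma_j$ of the free group $\pi_1(C^{(1)})$ sends the $k$-th relator to the $(k+1)$-st one. It extends to a map $\theta\colon C\to C$ that induces an automorphism of~$\pi_1(C)$. We choose $\theta$ so that it maps an open disc in the $k$-th $2$-cell homeomorphically onto the $(k+1)$-st open $2$-cell, and the rest of the cell into~$C^{(1)}$.

Let $Y_2$ be obtained from~$Y_1$ by attaching $C\times[0,1]$ along $\kappa$ and~$\kappa\circ\theta$. It contains the finite $2$-complex
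\[
Y\coloneqq Y_0\cup\bigl(C^{(1)}\times[0,1]\bigr)\cup(\text{the $2$-cell of~$\rho_0$}).
\]
The other cells of~$Y_2$ are the $2$-cells of the~$\rho_k$ with $k\ne0$, and one $3$-cell for each $k\in\Z$. The boundary of the $k$-th $3$-cell covers the cells of $\rho_k$ and~$\rho_{k+1}$ once each, and otherwise lies in $Y_0\cup(C^{(1)}\times[0,1])$. Working outwards from $k=0$, we see that $Y_2$ is obtained from~$Y$ by a sequence of elementary expansions. Thus $Y_2\simeq Y$, and it suffices to show that the composite $K\to K_1\to Y_1\subset Y_2$ is universally aspherical.

\smallskip
\emph{Step 4: Asphericity of the pushouts.}
Let $K\to B$ be a map to an aspherical space and put $G\coloneqq\pi_1(B)$. The space $B_1\coloneqq B\cup_KK_1$ is homotopy equivalent to the wedge of~$B$ with a rose. It is aspherical, with fundamental group $G_1\coloneqq G*\Phi_x$. The retraction $G_1\to\Phi_x$ killing~$G$ sends $y_i$ to~$x_i$. Hence both $\Phi_x$ and~$\Phi_y$ inject into~$G_1$.

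Up to homotopy, $B_2\coloneqq B\cup_KY_1$ is obtained from~$B_1$ by attaching $P_x$ and~$P_y$ along roses representing these two subgroups. So $B_2$ is aspherical and
\[
\pi_1(B_2)=\pi_1(P_x)*_{\Phi_x}G_1*_{\Phi_y}\pi_1(P_y).
\]
By the normal form theorem, this group contains $G_2\coloneqq D_x*_{\Phi_x}G_1*_{\Phi_y}D_y$. The group~$G_2$ is the multiple HNN extension of~$G_1$ with stable letters $\gamma_1,\dots,\gamma_m$ and relations~\eqref{eqn:gamma}.

The relators~$\rho_k$ are trivial in~$G_1$. By~\eqref{eqn:product}, the assignment $\lambda_{k,j}\mapsto\ell_{k,j}$ defines a homomorphism $\Lambda\to G_1$, and it is injective by~\eqref{eqn:free}. Its image contains all the associated subgroups of the HNN extension~$G_2$. By Britton's lemma, $\pi_1(C)\to G_2\le\pi_1(B_2)$ is injective.

Consequently, $B\cup_KY_2$ is a graph of spaces with aspherical vertex space~$B_2$, aspherical edge space~$C$, and $\pi_1$-injective attaching maps. It is therefore aspherical, and its fundamental group contains $\pi_1(B_2)\ge G_1\ge G$.
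\end{proof}

Let $R_N\subset R_\infty$ be the rose on $s_1,\dots,s_N$.

\begin{cor}
\label{cor:Y}
There is a finite $2$-complex~$Y$ such that for every $N\ge1$ there is a universally aspherical map $R_N\to Y$ for which $H^n_b(\pi_1(Y))\to H^n_b(\pi_1(R_N))$ is zero for all $n\ge1$.
\end{cor}

\begin{proof}
Take the composite $R_N\subset R_\infty\subset K\to Y$, where $K$ is given by Theorem~\ref{thm:infinite} and $Y$ by Theorem~\ref{thm:higman}. It is universally aspherical by Lemma~\ref{lem:formal}, and on fundamental groups it factors through~$\iota$.
\end{proof}

\section{The embedding theorem}
\label{sec:main}

Let $H$ be a group with an injective endomorphism and let $\Gamma$ be the corresponding ascending HNN extension. Monod and Popa~\cite{MP} showed that $H$ is co-amenable in~$\Gamma$, and consequently that the restriction map $H^n_b(\Gamma)\to H^n_b(H)$ is injective for every~$n$.

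\begin{thm}
\label{thm:main}
Let $X$ be a connected aspherical CW-complex with finitely generated fundamental group. Then there is a connected aspherical CW-complex~$Z$, obtained from~$X$ by attaching finitely many cells of dimension~$\le2$, such that $\pi_1(X)\to\pi_1(Z)$ is injective and $\pi_1(Z)$ is boundedly acyclic.

If $X$ is finite, then $\chi(Z)$ can be any sufficiently large integer.
\end{thm}

\begin{proof}
Let $Y$ be as in Corollary~\ref{cor:Y} and put $W\coloneqq Y\vee X$. For every sufficiently large~$N$, there is a $\pi_1$-surjective map $\pi\colon R_N\to W$. Let $i\colon R_N\to Y\subset W$ be given by Corollary~\ref{cor:Y}. It is universally aspherical by Lemma~\ref{lem:formal}. Taking $B=R_N$ in the definition shows in particular that $W$ is aspherical.

Let $Z$ be obtained from~$W$ by attaching $R_N\times[0,1]$ along $\pi$ at one end and along~$i$ at the other. Then $Z$ is obtained from~$X$ by attaching finitely many cells of dimension~$\le2$. If $X$ is finite, then $\chi(Z)=\chi(W)+N-1$, which proves the last assertion.

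\smallskip
\emph{Asphericity.}
The infinite cyclic cover~$\widehat Z$ of~$Z$ is a chain of copies~$W_k$ of~$W$, for $k\in\Z$. The cylinder between $W_k$ and~$W_{k+1}$ is attached to~$W_k$ by~$\pi$ and to~$W_{k+1}$ by~$i$. For $-\infty\le j\le k$, let $Z_{j,k}$ be the part of the chain from $W_j$ to~$W_k$. Then
\begin{equation}
\label{eqn:chain}
Z_{j,k+1}=Z_{j,k}\cup_{R_N}W,
\end{equation}
where $R_N\to W$ is the universally aspherical map~$i$. By induction on~$k$, the spaces $Z_{j,k}$ with $j$ finite are aspherical. Hence so are the increasing unions $Z_{-\infty,k}$ and~$\widehat Z$, and therefore $Z$ is aspherical.

Put $H_k\coloneqq\pi_1(Z_{-\infty,k})$. By~\eqref{eqn:chain} with $j=-\infty$, the maps $H_k\to H_{k+1}$ are injective. The deck transformation shifts the chain by one step, so
\[
\Gamma\coloneqq\pi_1(Z)=\Bigl(\bigcup_{k\in\Z}H_k\Bigr)\rtimes\Z
\]
is an ascending HNN extension of~$H_0$. The copy of~$X$ in~$W_0$ is a wedge summand of~$Z_{-\infty,0}$. Thus $\pi_1(X)\le H_0\le\Gamma$.

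\smallskip
\emph{Bounded acyclicity.}
The group~$H_0$ is generated by the images of the groups $\pi_1(W_k)$ with $k\le0$. Since $\pi$ is $\pi_1$-surjective, the image of $\pi_1(W_k)$ is contained in that of $\pi_1(W_{k+1})$. It follows that the homomorphism
\[
\pi_1(R_N)\xrightarrow{\ \pi_*\ }\pi_1(W_0)\longrightarrow H_0
\]
is surjective. Its composite with the inclusion $H_0\le H_1$ equals
\[
\pi_1(R_N)\xrightarrow{\ i_*\ }\pi_1(W_1)\longrightarrow H_1,
\]
which is zero on~$H^n_b$ for $n\ge1$ by Corollary~\ref{cor:Y}. By Lemma~\ref{lem:epi}, the restriction map $H^n_b(H_1)\to H^n_b(H_0)$ is zero. Hence the composite
\[
H^n_b(\Gamma)\longrightarrow H^n_b(H_1)\longrightarrow H^n_b(H_0)
\]
is zero. It is also injective, by the theorem of Monod and Popa. We conclude that $H^n_b(\Gamma)=0$ for all $n\ge1$.
\end{proof}

\begin{rem}
\label{rem:countable}
Sapir's theorem is used only to make the number of new cells finite. The same proof works with $R_\infty\subset K$ in place of $R_N\to Y$, and then it applies whenever $\pi_1(X)$ is countable. In this way, every countable group~$H$ embeds into a countable boundedly acyclic group of cohomological dimension at most $\max\{2,\cd H\}$.
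\end{rem}

\section{Applications}
\label{sec:applications}

\subsection{Finiteness properties}

\begin{cor}
\label{cor:finiteness}
Every finitely generated group~$H$ embeds into a finitely generated boundedly acyclic group~$\Gamma$ such that:
\begin{enumerate}[label=\enum]
\item if $H$ is of type~$\typeF$ or of type~$\typeF_n$, then so is~$\Gamma$;
\item the restriction map $H^n(\Gamma;V)\to H^n(H;V)$ is an isomorphism for all $n\ge3$ and all $\Z\Gamma$-modules~$V$;
\item $\cd\Gamma\le\max\{2,\cd H\}$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to a classifying space~$X$ of~$H$ with the relevant finiteness properties, and put $\Gamma\coloneqq\pi_1(Z)$. Part~(i) is immediate. Since $H^n(Z,X;V)=0$ for $n\ge3$, part~(ii) follows from the long exact sequence of the pair. Part~(iii) follows from~(ii).
\end{proof}

The embedding result for groups of type~$\typeF_n$ was first proved in~\cite{WWZZ}. The statement for type~$\typeF$ and the control of the dimension are new.

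\subsection{Euler characteristic and $\ell^2$-Betti numbers}

\begin{cor}
\label{cor:two-complex}
For every sufficiently large integer~$\chi$, there is a finite aspherical $2$-complex with Euler characteristic~$\chi$ whose fundamental group~$\Gamma$ is boundedly acyclic and contains a non-abelian free group. Moreover, $b_2^{(2)}(\Gamma)\ge\chi$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $X=S^1\vee S^1$. Since $\Gamma$ is infinite, we have $b_0^{(2)}(\Gamma)=0$, and the $\ell^2$-Euler--Poincar\'e formula~\cite{Lueck} gives $\chi=b_2^{(2)}(\Gamma)-b_1^{(2)}(\Gamma)$.
\end{proof}

Gromov asked whether a closed aspherical manifold with vanishing simplicial volume has vanishing Euler characteristic; see~\cite{LoMR}. Corollary~\ref{cor:two-complex} shows that the analogous implication fails for finite aspherical complexes, even if the entire bounded cohomology is assumed to vanish in positive degrees.

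\subsection{The $\ell^1$-seminorm of fundamental classes}
Cells of dimension two cannot kill a homology class of degree at least two, but they can kill its $\ell^1$-seminorm.

\begin{cor}
Let $M$ be an oriented closed connected aspherical smooth manifold of dimension $n\ge2$. Then $M$ is a $\pi_1$-injective subcomplex of a finite aspherical $n$-complex~$Z$ in which the real fundamental class of~$M$ is non-zero and has vanishing $\ell^1$-seminorm.
\end{cor}

\begin{proof}
Triangulate~$M$ and apply Theorem~\ref{thm:main}. Since $H_{n+1}(Z,M;\R)=0$, the class is non-zero. The singular bounded cohomology of~$Z$ agrees with that of~$\pi_1(Z)$ and so vanishes in degree~$n$. The seminorm then vanishes by duality~\cite{Gromov82}.
\end{proof}

\begin{rem}
The complexes constructed here are not manifolds, and our method does not decide whether a \emph{closed aspherical manifold} can have a non-amenable boundedly acyclic fundamental group. The restriction to trivial coefficients cannot be dropped, since the vanishing of bounded cohomology for all dual Banach coefficients characterizes amenability~\cite{Johnson}.
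\end{rem}

\end{document}
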